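\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}

\title{Blowup exponents for complex Monge-Amp\`ere equations\\ on projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that on any projective manifold, and for any volume form, the continuity method for the complex Monge-Amp\`ere equation with the sign of the Fano case can blow up only at a fixed closed and well-ordered set of exponents. At all other exponents the equation is solvable whenever a certain affine algebraic set is not contractible. We also show that blowup limits always have vanishing non-pluripolar Monge-Amp\`ere measure.
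\end{abstract}

\section{Introduction}
Let $X^n$ be a projective manifold and $\omega$ a K\"ahler metric on $X$, whose class need not be rational. Given $F\in C^\infty(X,\mathbb R)$ and $t\in\mathbb R$, we look for K\"ahler metrics $\omega_\vp=\omega+\ddbar\vp$ with
\begin{equation}\label{ma}
\omega_\vp^n=e^{F-t\vp}\omega^n.
\end{equation}
The case $t\leq 0$ was settled by Aubin and Yau \cite{Au,Ya}, and from now on $t>0$. Solutions satisfy
$$\Ric(\omega_\vp)=t\omega_\vp+\theta,\qquad \theta=\Ric(\omega)-\ddbar F-t\omega,$$
and up to additive constants they are the critical points of the Ding functional
$$D_t(\vp)=-tE(\vp)-\log\frac1V\int_Xe^{F-t\vp}\omega^n,\qquad E(\vp)=\frac{1}{(n+1)V}\sum_{j=0}^n\int_X\vp\,\omega_\vp^j\wedge\omega^{n-j},$$
where $V=\int_X\omega^n$. Let $\delta$ be the supremum of those $t$ for which $D_t$ is bounded below. For $t<\delta$ a solution can be found by minimization \cite{Ti,Be,Zh}.

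When $X$ is Fano and $\theta=(1-t)\omega$, equation \eqref{ma} is Aubin's continuity method. If there is no K\"ahler-Einstein metric, it blows up at the greatest Ricci lower bound $R(X)$ \cite{Sz}. Tian-Yau \cite{TY} expected the normalized potentials to approach a pluricomplex Green's function, and McCleerey-Tosatti \cite{MT} proved this using the partial $C^0$ estimate of \cite{Sz2}. That theory needs $\theta\geq0$, which also makes $D_t$ geodesically convex \cite{Bn2}. For large $t$ the form $\theta$ is negative, and $D_t$ is neither convex nor bounded below.

In dimension one, \eqref{ma} is the mean field equation, and it is understood for large $t$ as well. By Brezis-Merle, Li-Shafrir and Li \cite{BM,LS,Li}, blowup can only occur when $tV\in4\pi\mathbb N$. For all other $t$ the very low sublevel sets of the functional have the homotopy type of a finite-dimensional space of barycenters \cite{Ma}, and solutions exist \cite{CL,Dj}. In higher dimensions, the results that we know of concern small exponents, semipositive $\theta$, or the Dirichlet problem up to the first critical mass (see \cite{BB,LP,DWWZ}). We know of no earlier restriction on the exponents $t>\delta$ at which blowup can occur.

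Our main result gives such a restriction in all dimensions:

\begin{theorem}\label{main}
There is a closed and well-ordered (hence countable) subset $\Gamma\subset(0,\infty)$, depending only on $X$ and $[\omega]$, with the following properties.
\begin{itemize}
\item[(a)] Let $(t(\tau),F(\tau))$, $\tau\in[0,1]$, be a $C^1$ path in $(0,\infty)\times C^\infty(X)$, and let $\vp(\tau)$, $\tau\in[0,1)$, be a $C^1$ path of solutions of \eqref{ma}. If $t(1)\notin\Gamma$, then $\vp(\tau)$ is bounded in $C^\infty(X)$, and it subconverges to a solution as $\tau\to1$.
\item[(b)] If $[a,b]\subset(0,\infty)\setminus\Gamma$ and $\Lambda>0$, then there is $C$ such that every solution of \eqref{ma} with $t\in[a,b]$ and $\|F\|_{C^2}\leq\Lambda$ satisfies
\begin{equation}\label{est}
-C\leq E(\vp)\leq\sup_X\vp\leq C(1+|E(\vp)|).
\end{equation}
In particular, for fixed $F$ the solutions with $t\in[a,b]$ and $E(\vp)$ bounded above by a given constant form a compact subset of $C^\infty(X)$.
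\end{itemize}
\end{theorem}

The smallest element of $\Gamma$ is $\delta$ (Remark \ref{first}). Next, the role of the space of barycenters is played by an algebraic set. Let $\cP$ be the space of continuous $\omega$-psh functions, with the sup norm.

\begin{theorem}\label{exist}
For $t\notin\Gamma$, the inverse system of sublevel sets $\{D_t<-N\}\subset\cP$, $N\to\infty$, is isomorphic up to homotopy to a complex affine algebraic set $Y_t$. The homotopy type of $Y_t$ depends only on $X$, $[\omega]$ and the component of $(0,\infty)\setminus\Gamma$ that contains $t$. If $Y_t$ is not contractible, then \eqref{ma} has a smooth solution for every $F$.
\end{theorem}

The empty set counts as not contractible, and it occurs for $t<\delta$. Some hypothesis is needed, since on a Fano manifold Aubin's equation has no solution for $R(X)<t<1$. One consequence is that the equivariant criterion of \cite{Ti,TY} produces solutions even when $F$ has no symmetry at all. For a finite group $G$ of holomorphic isometries of $\omega$, let $\delta_G$ be the supremum of those $t$ for which $D_t$ is bounded below on the $G$-invariant elements of $\cP$. This number is independent of $F$, and is at least Tian's invariant $\alpha_G$.

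\begin{corollary}\label{group}
If $G$ is a $p$-group, $t<\delta_G$ and $t\notin\Gamma$, then $p$ divides $\chi(Y_t)$, and \eqref{ma} is solvable for every $F$. In particular, on an abelian variety \eqref{ma} is solvable for every $F$ and every $t\notin\Gamma$.
\end{corollary}

Lastly, the homogeneous Monge-Amp\`ere equation found in \cite{MT} persists at every blowup, with no assumption on $c_1(X)$ or $\theta$.

\begin{theorem}\label{green}
Let $\vp_j$ solve \eqref{ma} with data $(t_j,F_j)$, where $t_j\in[a,b]\subset(0,\infty)$ and $\|F_j\|_{C^2}\leq\Lambda$. Suppose that $\sup_X\vp_j\to\infty$ and that $\vp_j-\sup_X\vp_j\to\rho$ in $L^1(X)$. Then the non-pluripolar Monge-Amp\`ere measure of $\rho$ vanishes.
\end{theorem}

\begin{remark}
For $n=1$ the classical results are stronger than ours: the critical set is explicit, and compactness holds with no bound on $E$. We do not obtain these two features in higher dimensions, nor do we extend the statement of \cite{MT} that $\rho$ has analytic singularities. See the end of section \ref{sectg}.
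\end{remark}

\begin{remark}
The proofs build on several earlier ideas. Dual $L^2$ norms are used as by Berndtsson-Lempert \cite{BL}, and local singularity exponents attached to a linear functional were studied in \cite{BGY}. Proposition \ref{psh} is a version of Kiselman's minimum principle \cite{Ki}, and Proposition \ref{berg} is modeled on Demailly's proof of Siu's theorem \cite{De}. On curves, our parameter $\xi$ is a relative of the extension classes that describe spherical cone metrics in \cite{LSX}.
\end{remark}

In section \ref{sectd} we write $D_t$ as a minimum of geodesically convex functionals, indexed by a vector $\xi$ in a finite-dimensional space, and show that every solution is a global minimizer of one of them. In section \ref{sectm} we minimize in $\vp$ instead, and obtain a psh function $m_t(\xi)$ whose singularities are trapped by analytic ones. The polar sets of these functions are algebraic, and $\Gamma$ records where they jump. This gives Theorem \ref{main} in section \ref{sectc}. Section \ref{sectu} proves Theorem \ref{exist} and Corollary \ref{group} by Morse theory for $m_t$, and section \ref{sectg} proves Theorem \ref{green}.

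\section{The extended Ding functional}\label{sectd}
We write $\MA(\vp)=\omega_\vp^n/V$, $\nu=e^F\omega^n/V$ and $J(\vp)=V^{-1}\int_X\vp\,\omega^n-E(\vp)$. For pluripotential theory, and for the finite energy class $\mathcal E^1$, we refer to \cite{GZ}. We will use the standard inequalities
\begin{equation}\label{IJ}
0\leq J(\vp)\leq\sup_X\vp-E(\vp)\leq J(\vp)+C,\qquad 0\leq E(\vp)-\int_X\vp\,\MA(\vp)\leq nJ(\vp),
\end{equation}
and Ding's inequality $J(\lambda\vp)\leq\lambda^{1+1/n}J(\vp)$ for $\lambda\in[0,1]$ \cite{Di}. We also need the Moser-Trudinger inequality of \cite{BB} and \cite[Corollary 2.2]{DGL}: for each $k>0$ there is $C_k$ with
\begin{equation}\label{mt}
\log\int_Xe^{-k\vp}\omega^n\leq C_k(1-E(\vp))\qquad\text{for all }\vp\in\mathcal E^1\text{ with }\sup_X\vp=0.
\end{equation}

Let $\Omega\subset\mathbb C$ be a disc or an annulus. Every continuous map $\partial\Omega\to\cP$ extends uniquely to a continuous $\omega$-psh function $\Phi$ on $X\times\overline\Omega$ with $(\omega+\ddbar\Phi)^{n+1}=0$. This follows from the case of smooth data \cite{Ch,Bo} by uniform approximation, because $\Phi$ depends monotonically on its boundary values. The function $z\mapsto E(\Phi_z)$ is harmonic \cite[\S6]{BBGZ}. Rotation invariant data on an annulus give the geodesic $\gamma(\vp,\psi;s)$, $s\in[0,1]$, from $\vp$ to $\psi$. It is Lipschitz in $s$, and jointly continuous in its three arguments.

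Fix a very ample line bundle $A$ and a basis $g_1,\dots,g_q$ of $H^0(X,A)$. Let $h$ be the metric on $A$ with $\sum|g_i|_h^2=1$, and $\omega_A>0$ its curvature. Given $T,\Lambda>0$, we call an integer $\ell$ \emph{large} if
\begin{equation}\label{large}
(\ell-n-1)\omega_A+\Ric(\omega)-\ddbar F>T\omega\qquad\text{whenever }\|F\|_{C^2}\leq\Lambda.
\end{equation}
Unless stated otherwise, $\ell$ is large, $\|F\|_{C^2}\leq\Lambda$ and all exponents lie in $(0,T]$. For $r\geq1$ let
$$W=W_{\ell,r}=H^0(X,A^\ell)^{\oplus r},\qquad \|u\|^2_{t\vp}=\int_X|u|^2_{h^\ell}e^{-t\vp}\nu.$$
We denote the dual norm on $W^*$ by the same symbol, and fix a Hermitian reference norm $|\cdot|$ on $W^*$. For $\vp\in\cP$ and $\xi\in W^*$ define
$$\cD_t(\vp,\xi)=\log\|\xi\|^2_{t\vp}-tE(\vp),\qquad m_t(\xi)=\inf_{\vp\in\cP}\cD_t(\vp,\xi)\in[-\infty,\infty).$$
Adding a constant to $\vp$ does not change $\cD_t$. Changing $F$, or changing $\omega$ within its class, alters $m_t$ by a bounded amount.

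\begin{lemma}\label{basic}
\begin{itemize}
\item[(a)] If $\Phi$ is as above and $\xi(z)$ is holomorphic on an open subset of $\Omega$, then $\cD_t(\Phi_z,\xi(z))$ is subharmonic there. In particular $\cD_t(\cdot,\xi)$ is convex along geodesics.
\item[(b)] For any $\ell$ and any $0<t<t'$, setting $\kappa=t(1-(t/t')^{1/n})>0$, we have
$$m_{t'}(\xi)\leq\cD_{t'}\left(\tfrac{t}{t'}\vp,\xi\right)\leq\cD_t(\vp,\xi)-\kappa J(\vp).$$
In particular $m_t$ is nonincreasing in $t$.
\item[(c)] There is $C_1$ such that if $\sup_X\vp=0$ then
$$\log|\xi|^2-C_1(1-E(\vp))\leq\cD_t(\vp,\xi)\leq\log|\xi|^2-tE(\vp)+C_1.$$
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{large}, the metric $h^\ell e^{-t\Phi}\nu$ on the pullback of $L=A^\ell\otimes K_X^{-1}$ to $X\times\Omega$ has semipositive curvature. Berndtsson's theorem \cite{Bn} says that the $L^2$ metric on the bundle with fiber $H^0(X,K_X\otimes L)$ is then semipositively curved, so $\log\|\xi(z)\|^2_{t\Phi_z}$ is subharmonic. The theorem is stated for smooth metrics, and we reduce to that case by adding $\ve|z|^2$ to the weight and using Richberg's regularization. Since $E(\Phi_z)$ is harmonic, (a) follows.

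In (b) the two dual norms coincide, while with $\lambda=t/t'$ Ding's inequality gives
$$t'E(\lambda\vp)-tE(\vp)=tJ(\vp)-t'J(\lambda\vp)\geq\kappa J(\vp).$$
For (c), note that $C^{-1}\|u\|_0^2\leq\|u\|_{t\vp}^2\leq C\|u\|_0^2\int_Xe^{-t\vp}\omega^n$. Now dualize and use \eqref{mt}.
\end{proof}

The link with \eqref{ma} comes from the choice $r=q^\ell$. The vector $S\in W$ of all products $g_{i_1}\cdots g_{i_\ell}$ has $|S|_{h^\ell}\equiv1$, so $\|S\|^2_{t\vp}=\int_Xe^{-t\vp}\nu$. Let
$$H=\{\xi\in W^*\ |\ \xi(S)=1\},\qquad \xi_\vp=\frac{\langle\,\cdot\,,S\rangle_{t\vp}}{\|S\|^2_{t\vp}}\in H.$$
Then $\xi_\vp$ is the point of $H$ closest to the origin for the norm $\|\cdot\|_{t\vp}$, and $\|\xi_\vp\|_{t\vp}=\|S\|^{-1}_{t\vp}$. Therefore
\begin{equation}\label{min}
D_t(\vp)=\cD_t(\vp,\xi_\vp)=\min_{\xi\in H}\cD_t(\vp,\xi).
\end{equation}
Since $|\xi_\vp(u)|\leq\sup_X|u|_{h^\ell}$, all the points $\xi_\vp$ lie in one closed ball $B\subset H$, independent of $t$, $F$ and $\vp$.

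\begin{proposition}\label{minimizer}
If $\vp$ solves \eqref{ma}, then $m_t(\xi_\vp)=D_t(\vp)=-tE(\vp)$. Consequently $tE(\vp)\geq-C$, where $C$ depends only on $X,\omega,T$ and $\Lambda$.
\end{proposition}
\begin{proof}
Take $\psi\in\cP$ and write $\gamma(\vp,\psi;s)=\vp+v_s$, so that $\|v_s\|_\infty\leq Cs$. The equation and the concavity of $E$ give
$$D_t(\vp+v_s)-D_t(\vp)\geq-t\int_Xv_s\,\MA(\vp)-\log\int_Xe^{-tv_s}\MA(\vp)\geq-C's^2.$$
By \eqref{min}, the convex function $f(s)=\cD_t(\vp+v_s,\xi_\vp)$ then satisfies $f(s)\geq f(0)-C's^2$. Hence $f(1)\geq f(0)$, so $\vp$ minimizes $\cD_t(\cdot,\xi_\vp)$. Finally, $\int_Xe^{-t\vp}\nu=1$ and $m_t(\xi_\vp)\leq\cD_t(0,\xi_\vp)\leq C$.
\end{proof}

\section{The marginal function}\label{sectm}
We now study $m_t$ as a function on $W^*$, for arbitrary $r$. It is upper semicontinuous, being an infimum of continuous functions, and $m_t(\lambda\xi)=m_t(\xi)+\log|\lambda|^2$.

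\begin{lemma}\label{select}
Let $Z$ be a locally compact separable metric space, and let $\xi:Z\to W^*$ and $f:Z\to\mathbb R$ be continuous with $m_t(\xi(z))<f(z)$ for all $z$. Then there is a continuous map $z\mapsto\vp_z\in\cP$ with $\cD_t(\vp_z,\xi(z))<f(z)$ for all $z$.
\end{lemma}
\begin{proof}
Choose a locally finite open cover $U_1,U_2,\dots$ and $\vp_i\in\cP$ such that $\cD_t(\vp_i,\xi(z))<f(z)$ on $U_i$. Choose continuous $\chi_i:Z\to[0,1]$ supported in $U_i$, such that at every point some $\chi_i$ equals $1$. Set $\psi_0=0$ and $\psi_i(z)=\gamma(\psi_{i-1}(z),\vp_i;\chi_i(z))$. This sequence of continuous maps is locally eventually constant, and we let $\vp_z$ be its limit. If $\chi_i(z)=1$ then $\psi_i(z)=\vp_i$ satisfies the required inequality, and by convexity all later steps preserve it.
\end{proof}

\begin{proposition}\label{psh}
The function $m_t$ is psh on $W^*$, or identically $-\infty$.
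\end{proposition}
\begin{proof}
Let $\xi(z)$, $|z|\leq1$, be an affine disc, and let $f>m_t(\xi(\cdot))$ be continuous on the unit circle. Take boundary data $\vp_z$ from Lemma \ref{select} and let $\Phi$ be their extension to the disc. By Lemma \ref{basic} (a),
$$m_t(\xi(0))\leq\cD_t(\Phi_0,\xi(0))\leq\frac1{2\pi}\int_0^{2\pi}f(e^{\sqrt{-1}s})\,ds.$$
Letting $f$ decrease to $m_t(\xi(\cdot))$ gives the sub-mean value inequality.
\end{proof}

The next estimate is the key point. It places a function with analytic singularities between $m_t$ and $m_{t'}$, however close $t'$ is to $t$.

\begin{proposition}\label{berg}
Let $t<t'$, and let $U'\Subset U\Subset W^*\setminus\{0\}$ be balls. Then there are positive constants $c,c',C$ and a real analytic function $K=\sum_i|f_i|^2$ on $U$, with $f_i$ holomorphic, such that on $U'$ we have
$$m_{t'}\leq c'\log K+C,\qquad \log K\leq c\,m_t+C.$$
\end{proposition}
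\begin{proof}
If $m_{t'}\equiv-\infty$ we take $K=0$. Otherwise let $d=\dim W$, take $\kappa$ from Lemma \ref{basic} (b), and define $k$ by $k\kappa=d(t+\kappa)+1$. Let $K$ be the Bergman kernel of $L^2(U,e^{-km_{t'}})$ on the diagonal. The Ohsawa-Takegoshi theorem and the mean value inequality give (see \cite[Proposition 3.1]{De})
\begin{equation}\label{dem}
C^{-1}e^{km_{t'}(\xi)}\leq K(\xi)\leq C\ve^{-2d}\exp\Big(k\sup_{|\eta|\leq\ve}m_{t'}(\xi+\eta)\Big),
\end{equation}
whenever the $\ve$-ball around $\xi$ lies in $U$. This proves the first inequality, and shows that $K$ is bounded on $U'$.

For the second one, it is therefore enough to show that if $\xi\in U'$ and $m_t(\xi)<-N$, with $N$ larger than a uniform constant, then $\log K(\xi)\leq C-N/(2C_1)$. Put $R=N/(2C_1)$, and choose $\vp\in\cP$ with $\sup_X\vp=0$ and $\cD_t(\vp,\xi)<-N$. Lemma \ref{basic} (c) forces $E(\vp)\leq-R$. Since $E$ is affine on the geodesic from $0$ to $\vp$, that geodesic contains a point $\psi$ with $E(\psi)=-R$. The maximum principle gives $\vp\leq\psi\leq0$, so $\sup_X\psi=0$ and $J(\psi)\geq R-C$. Convexity gives $\cD_t(\psi,\xi)\leq C$.

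Let $\psi'=(t/t')\psi$. By Lemma \ref{basic} (b) and (c), for all $\eta\in W^*$,
$$\cD_{t'}(\psi',\xi)\leq C-\kappa R,\qquad \cD_{t'}(\psi',\eta)\leq\log|\eta|^2+tR+C.$$
With $\ve^2=e^{-(t+\kappa)R}$, the triangle inequality for $\|\cdot\|_{t'\psi'}$ then shows that
$$m_{t'}(\xi+\eta)\leq\cD_{t'}(\psi',\xi+\eta)\leq C-\kappa R\qquad\text{for }|\eta|\leq\ve.$$
Inserting this in \eqref{dem} we obtain $\log K(\xi)\leq C+d(t+\kappa)R-k\kappa R=C-R$, as desired.
\end{proof}

\section{Understanding the critical exponents}\label{sectc}
For any $\ell$ and $\xi\in W_{\ell,r}^*$ define
$$\delta(\xi)=\inf\{t>0\ |\ m_t(\xi)=-\infty\}\in[0,\infty],\qquad\Sigma_t=\{\xi\ |\ \delta(\xi)\leq t\}.$$
These do not depend on $F$, nor on the choice of $\omega$ in its class. By monotonicity, $m_t(\xi)$ is finite for $t<\delta(\xi)$ and equals $-\infty$ for $t>\delta(\xi)$. If $t$ is less than Tian's invariant $\alpha>0$ \cite{Ti}, then $\int_Xe^{-t\vp}\omega^n$ is uniformly bounded when $\sup_X\vp=0$. Hence $\delta(\xi)\geq\alpha$ for $\xi\neq0$. Let
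$$\Gamma_\ell=\{\delta(\xi)\ |\ 0\neq\xi\in W_{\ell,r}^*,\ r\geq1\},\qquad \Gamma=\{t\in(0,\infty)\ |\ t\in\Gamma_\ell\text{ for all sufficiently large }\ell\}.$$

\begin{proposition}\label{noeth}
If $\ell$ is large, then:
\begin{itemize}
\item[(a)] $\Sigma_t$ is an algebraic cone in $W^*$ for all $t<T$;
\item[(b)] $\Gamma_\ell\cap(0,T)$ is well-ordered, and closed in $(0,T)$;
\item[(c)] $\Gamma_{\ell+1}\cap(0,T)\subset\Gamma_\ell$.
\end{itemize}
\end{proposition}

Thus $\Gamma\cap(0,T)$ is the decreasing intersection of the sets $\Gamma_\ell\cap(0,T)$ over all large $\ell$. Since $T$ is arbitrary, $\Gamma$ is closed and well-ordered. By compactness, an interval $[a,b]$ disjoint from $\Gamma$ is disjoint from $\Gamma_\ell$ for all sufficiently large $\ell$. On such an interval the singularities of $m_t$ are logarithmic:

\begin{proposition}\label{loj}
Let $\ell$ be large and $[a,b]\subset(0,T)\setminus\Gamma_\ell$. Then $\Sigma=\Sigma_t$ is independent of $t\in[a,b]$. Set $d_\Sigma=\min(1,\mathrm{dist}(\cdot,\Sigma))$. For each compact $Q\subset W^*\setminus\{0\}$ there are $c,C>0$ such that
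$$C\log d_\Sigma-C\leq m_t\leq c\log d_\Sigma+C\qquad\text{on }Q,$$
for all $t\in[a,b]$ and $\|F\|_{C^2}\leq\Lambda$.
\end{proposition}

We first deduce the main theorem from these two propositions.

\begin{proof}[Proof of Theorem \ref{main}]
We begin with (b). Choose $T>b'>b$ and a large $\ell$ with $[a,b']\cap\Gamma_\ell=\emptyset$, and take $r=q^\ell$. Proposition \ref{loj}, applied to $[a,b']$ and $Q=B$, gives
$$m_{b'}\geq Cm_t-C\qquad\text{on }B,\text{ for all }t\in[a,b].$$
If $\vp$ is a solution, then Lemma \ref{basic} (b) and Proposition \ref{minimizer} yield
\begin{equation}\label{Jest}
\kappa J(\vp)\leq\cD_t(\vp,\xi_\vp)-m_{b'}(\xi_\vp)=m_t(\xi_\vp)-m_{b'}(\xi_\vp)\leq C(1+|E(\vp)|),
\end{equation}
where $\kappa$ has a positive lower bound for $t\in[a,b]$. Together with \eqref{IJ} and the lower bound for $E$ in Proposition \ref{minimizer}, this proves \eqref{est}.

If $E(\vp)$ is bounded above, then $\sup_X\vp$ and $E(\vp)$ are bounded, so \eqref{mt} bounds $e^{-t\vp}$ in $L^2$. Ko\l odziej's estimate \cite{Ko} then bounds $\|\vp\|_\infty$. The Laplacian estimate of \cite{Au,Ya}, followed by the Evans-Krylov and Schauder estimates, bounds all derivatives of $\vp$ in terms of those of $F$.

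For (a), note that $t(\tau)$ lies in an interval $[a,b]$ disjoint from $\Gamma$ when $\tau$ is close to $1$. Differentiating the identity $\int_Xe^{F-t\vp}\omega^n=V$ gives
$$t\frac{d}{d\tau}E(\vp)=t\int_X\dot\vp\,\MA(\vp)=\int_X(\dot F-\dot t\vp)\,\MA(\vp).$$
By \eqref{IJ} and \eqref{Jest} we have $|\int_X\vp\,\MA(\vp)|\leq C(1+|E(\vp)|)$, and so
$$\Big|\frac{d}{d\tau}E(\vp)\Big|\leq C\big(|\dot t|+\|\dot F\|_\infty\big)(1+|E(\vp)|).$$
Gronwall's lemma shows that $E(\vp(\tau))$ stays bounded, and the previous paragraph applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{noeth}]
(a) Fix balls $U'\Subset U$ as in Proposition \ref{berg}. For $t<t_1<t_2<T$ that proposition gives an analytic set $\{K=0\}$ such that, inside $U'$,
$$\Sigma_t\subset\{m_{t_1}=-\infty\}\subset\{K=0\}\subset\{m_{t_2}=-\infty\}\subset\Sigma_{t_2}.$$
Letting $t_2$ decrease to $t$, we see that $\Sigma_t\cap U'$ is an intersection of analytic sets, and hence analytic. Since $\Sigma_t$ is a cone, it is algebraic by Chow's theorem.

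(b) If $\xi=(\xi_1,\dots,\xi_r)$ then $\|\xi\|^2_{t\vp}=\sum\|\xi_i\|^2_{t\vp}$. Two tuples with the same span in $H^0(X,A^\ell)^*$ thus have comparable norms, uniformly in $t\vp$. So all values in $\Gamma_\ell$ are attained with the single choice $r=\dim H^0(X,A^\ell)$.

A strictly decreasing sequence in $\Gamma_\ell\cap(0,T)$ would now give a strictly decreasing sequence of algebraic sets, which is impossible. Suppose next that $t_j\in\Gamma_\ell$ strictly increase to $t<T$, and that $t\notin\Gamma_\ell$. Then $\Sigma_t=\bigcup_j\Sigma_{t_j}$. By Baire's theorem each irreducible component of $\Sigma_t$ lies in some $\Sigma_{t_j}$, so $\Sigma_t=\Sigma_{t_j}$ for $j$ large. This contradicts $\Sigma_{t_j}\subsetneq\Sigma_{t_{j+1}}$.

(c) We use Skoda's division theorem \cite{Sk} in the following form. If $L$ is a line bundle with a semipositive continuous metric, then every $u\in H^0(X,K_X\otimes L\otimes A^{n+2})$ can be written as $\sum g_iu_i$, with $u_i\in H^0(X,K_X\otimes L\otimes A^{n+1})$ and $\sum\|u_i\|^2\leq C_n\|u\|^2$. Here the $L^2$ norms are defined by $h$ and the metric of $L$. By \eqref{large} we may take $L=A^{\ell-n-1}\otimes K_X^{-1}$ with the metric $h^{\ell-n-1}e^{-t\vp}\nu$.

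Let $M:W_{\ell,qr}\to W_{\ell+1,r}$ be given on each block by $(u_i)\mapsto\sum g_iu_i$. It has norm at most $1$ by Cauchy-Schwarz. Together with Skoda's theorem this gives
$$\|M^*\xi\|^2_{t\vp}\leq\|\xi\|^2_{t\vp}\leq C_n\|M^*\xi\|^2_{t\vp}\qquad\text{for all }t\leq T,\ \vp\in\cP.$$
Hence $\delta(\xi)=\delta(M^*\xi)$ whenever $\delta(\xi)<T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{loj}]
We may assume that $F=0$. Choose $0<a'<a$ and $b<b'<T$ with $[a',b']\cap\Gamma_\ell=\emptyset$. Then $\{m_t=-\infty\}=\Sigma_t=\Sigma$ for all $t\in[a',b']$.

Near a given point of $Q$, apply Proposition \ref{berg} to the pairs $a'<a$ and $b<b'$. We obtain real analytic functions $K_1,K_2\geq0$, both with zero set $\Sigma$, such that for $t\in[a,b]$
$$C\log K_2-C\leq m_b\leq m_t\leq m_a\leq c\log K_1+C.$$
On a smaller neighborhood we have $K_1\leq Cd_\Sigma$ since $K_1$ is Lipschitz, and $K_2\geq C^{-1}d_\Sigma^{\,k}$ for some $k$ by \L ojasiewicz's inequality. Covering $Q$ by finitely many such neighborhoods completes the proof.
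\end{proof}

\begin{remark}\label{first}
We have $\min\Gamma=\delta$. Indeed $\cD_t(\vp,\xi)\geq D_t(\vp)+\log|\xi|^2-C$, so $\delta(\xi)\geq\delta$ for $\xi\neq0$. Conversely, if $t<\min\Gamma$ then $\Sigma_t=\{0\}$ for $\ell$ sufficiently large. Then $m_t$ is bounded below on $B$ by Proposition \ref{loj}, and so is $D_t$ by \eqref{min}.
\end{remark}

\section{The unstable locus}\label{sectu}
In this section $r=q^\ell$, $\ell$ is large and $t<T$. We define the affine algebraic set
$$Y_t=\Sigma_t\cap H.$$
We use two facts of semialgebraic geometry \cite[Chapter 9]{BCR}. First, after enlarging the ball $B$, the set $Y_t\cap B$ is a deformation retract of $Y_t$. Second, the pair $(B,Y_t\cap B)$ can be triangulated, so $Y_t\cap B$ has a fundamental system of neighborhoods in $B$ that deformation retract onto it.

\begin{proposition}\label{type}
If $t\notin\Gamma_\ell$, then the inverse system $\{D_t<-N\}$ is isomorphic up to homotopy to $Y_t$. For every $t$, the homotopy type of $Y_t$ is independent of the choices of $A$, $g_i$ and $\ell$.
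\end{proposition}

\begin{proposition}\label{C1}
Let $t\notin\Gamma_\ell$ and $\xi\notin\Sigma_t$. Then $\cD_t(\cdot,\xi)$ has a minimizer $\vp\in\cP$. Any minimizer satisfies
\begin{equation}\label{EL}
\MA(\vp)=\frac{|u|^2_{h^\ell}e^{-t\vp}\nu}{\|u\|^2_{t\vp}},\qquad\text{where }\xi=\langle\,\cdot\,,u\rangle_{t\vp}.
\end{equation}
Moreover $m_t$ is $C^1$ on $W^*\setminus\Sigma_t$, and $dm_t(\xi)=d_\xi\cD_t(\vp,\xi)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{exist}]
Given $F$ and $t\notin\Gamma$, choose $T>t$, $\Lambda\geq\|F\|_{C^2}$ and a large $\ell$ with $t\notin\Gamma_\ell$. The first two assertions follow from Propositions \ref{type} and \ref{loj}. We assume that \eqref{ma} has no solution, and show that $Y_t$ is contractible.

Let $\xi\in H\setminus Y_t$, with minimizer $\vp$. Since $\xi_\vp$ is the orthogonal projection of $0$ to $H$, Proposition \ref{C1} gives
$$dm_t(\xi)(\xi_\vp-\xi)=-2\,\frac{\|\xi-\xi_\vp\|^2_{t\vp}}{\|\xi\|^2_{t\vp}}.$$
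If $\xi=\xi_\vp$, then $u$ is a multiple of $S$, and \eqref{EL} says that $\vp$ plus a constant solves \eqref{ma} weakly. Bounded weak solutions are smooth \cite{ST}, so this case does not occur.

Thus $dm_t(\xi)(\xi_\vp-\xi)<0$. As $dm_t$ is continuous and $B$ is convex, a partition of unity gives a smooth map $\eta:H\setminus Y_t\to B$ with $dm_t(\xi)(\eta(\xi)-\xi)<0$. The flow of the vector field $\eta(\xi)-\xi$ does not leave $B$. It decreases $m_t$ at a definite rate on the set $B\cap\{m_t\geq-N\}$, which is compact and disjoint from $Y_t$. Following the flow until it reaches the level $-N$ therefore gives a retraction of $B$ onto $B\cap\{m_t\leq-N\}$.

By Proposition \ref{loj}, for $N$ large this set lies in a neighborhood that retracts onto $Y_t\cap B$. So $Y_t\cap B$ is a retract of a ball. It is therefore nonempty and contractible, and so is $Y_t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{type}]
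Let $\cP_N=\{D_t<-N\}$ and $O_N=B\cap\{m_t<-N\}$. By \eqref{min}, $\vp\mapsto\xi_\vp$ is a continuous map $\cP_N\to O_N$, compatible with the inclusions. Lemma \ref{select} gives a continuous map $\beta:O_N\to\cP$ with $\cD_t(\beta(\xi),\xi)<-N$, and it takes values in $\cP_N$ by \eqref{min}.

These two maps are homotopy inverses. Indeed, $\cD_t(\beta(\xi),\cdot)$ is nonincreasing along the segment from $\xi$ to $\xi_{\beta(\xi)}$, so this segment lies in $O_N$. Along the geodesic from $\vp$ to $\beta(\xi_\vp)$ we have $D_t\leq\cD_t(\cdot,\xi_\vp)<-N$ by convexity, so this geodesic lies in $\cP_N$.

By Proposition \ref{loj}, the sets $O_N$ form a fundamental system of neighborhoods of $Y_t\cap B$ in $B$. The two facts recalled above now give the first assertion.

The sets $\cP_N$ do not involve $A$, $g_i$ or $\ell$. So two choices give homotopy equivalent sets $Y_t$ as long as $t$ lies in neither of the two sets $\Gamma_\ell$. Since these are well-ordered, any $t$ can be replaced by a slightly larger exponent that avoids both, without changing either $Y_t$.
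\end{proof}

\begin{proof}[Proof of Proposition \ref{C1}]
The functional $\cD_t(\cdot,\xi)$ extends to $\mathcal E^1$ and is continuous along decreasing sequences. So its infimum is unchanged, and Lemma \ref{basic} (b) still holds. Choose $t'>t$ with $[t,t']\subset(0,T)\setminus\Gamma_\ell$. Then $\cD_t(\vp,\xi)\geq\kappa J(\vp)+m_{t'}(\xi)$, and $m_{t'}$ is locally bounded below off $\Sigma_t$. Locally uniformly in $\xi$, we may therefore minimize over an $L^1$-compact set
$$\mathcal C=\{\vp\in\mathcal E^1\ |\ \sup_X\vp=0,\ E(\vp)\geq-C\}.$$
On $\mathcal C$ the functions $e^{-t\vp}$ are bounded in $L^2$ by \eqref{mt}, so the norm $\|\cdot\|_{t\vp}$ depends continuously on $\vp$. Since $E$ is upper semicontinuous, there is a minimizer $\vp\in\mathcal C$.

For $v\in C^0(X)$, let $P(\vp+\ve v)$ be the largest $\omega$-psh function below $\vp+\ve v$. The dual norm increases with the weight, so
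$$\ve\mapsto\log\|\xi\|^2_{t(\vp+\ve v)}-tE(P(\vp+\ve v))$$
is minimal at $\ve=0$. The derivative of $E(P(\vp+\ve v))$ at $0$ is $\int_Xv\,\MA(\vp)$ by \cite[Lemma 4.2]{BBGZ}, and differentiating gives \eqref{EL}. The density in \eqref{EL} is in $L^2$, so $\vp$ is continuous by \cite{Ko} and the uniqueness of solutions in $\mathcal E^1$.

Next we check that $d_\xi\cD_t(\vp,\xi)$ does not depend on the minimizer. Let $\vp_s$ be the geodesic between two minimizers. By convexity, $\cD_t(\vp_s,\xi)=m_t(\xi)$ for all $s$. Fix $\eta\in W^*$ and put $y(s)=\partial_\xi\cD_t(\vp_s,\xi)(\eta)\in\mathbb C$. For $f$ holomorphic on the strip $0<\mathrm{Re}\,\zeta<1$ and $\ve>0$, the function
$$\ve^{-1}\big(\cD_t(\vp_{\mathrm{Re}\,\zeta},\xi+\ve f(\zeta)\eta)-m_t(\xi)\big)$$
is subharmonic by Lemma \ref{basic} (a). Letting $\ve\to0$, we find that $\mathrm{Re}\big(f(\zeta)y(\mathrm{Re}\,\zeta)\big)$ is subharmonic for every $f$. Taking for $f$ all complex multiples of $1$ and of $\zeta$ shows that $y(\mathrm{Re}\,\zeta)$ and $\zeta y(\mathrm{Re}\,\zeta)$ are both harmonic. This forces $y$ to be constant.

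Call this common differential $\lambda(\xi)$. The norms $\|\cdot\|_{t\vp}$, $\vp\in\mathcal C$, form a compact family, so locally uniformly
\begin{equation}\label{semi}
m_t(\xi+\eta)\leq m_t(\xi)+\lambda(\xi)(\eta)+C|\eta|^2.
\end{equation}
In particular $m_t$ is continuous off $\Sigma_t$. If $\xi_j\to\xi$, then any limit in $\mathcal C$ of minimizers for $\xi_j$ is a minimizer for $\xi$, so $\lambda$ is continuous. Combining \eqref{semi} with the same inequality with $\xi$ and $\xi+\eta$ exchanged, we conclude that $m_t$ is $C^1$ with differential $\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{group}]
By Proposition \ref{type} we may compute $\chi(Y_t)$ with $F=0$, a $G$-linearized very ample $A$, and a basis $g_i$ that is orthonormal for a $G$-invariant inner product. Then $G$ acts on $W=\mathrm{Hom}(H^0(X,A)^{\otimes\ell},H^0(X,A^\ell))$. It fixes $S$, which is the multiplication map, and it preserves $\cD_t$. So $G$ acts on $Y_t$. If there is no fixed point, then all orbits have cardinality divisible by $p$, and an equivariant triangulation shows that $p$ divides $\chi(Y_t)$. In that case Theorem \ref{exist} applies.

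Suppose then that $\xi\in Y_t$ is fixed. Choose $t'>t$ such that $D_{t'}$ is bounded below on $G$-invariant functions, and take $T>t'$. For every $N$ the set $\mathcal U=\{\vp\in\cP\ |\ \cD_{t'}(\vp,\xi)<-N\}$ is nonempty and $G$-invariant. We claim that it contains a $G$-invariant function. For $N$ large this contradicts \eqref{min} and the choice of $t'$.

Take a chain $1=G_0\lhd G_1\lhd\dots\lhd G_k=G$ with quotients of order $p$. Suppose that $\vp\in\mathcal U$ is $G_i$-invariant, and let $g$ generate $G_{i+1}/G_i$. The geodesics joining $\vp,g\vp,\dots,g^p\vp=\vp$ form a loop of $G_i$-invariant elements of $\mathcal U$, on which $g$ acts as the rotation by $2\pi/p$. Let $\Phi$ be the extension of this loop to the disc. Then $\Phi_0$ is $G_{i+1}$-invariant by uniqueness, and $\Phi_0\in\mathcal U$ by Lemma \ref{basic} (a). The claim follows by induction.

Finally let $X$ be an abelian variety. Solvability for all $F$ depends only on $[\omega]$, so we may take $\omega$ flat. Let $G$ be the group of translations by $2^k$-torsion points. The $G$-invariant $\omega$-psh functions are those of the form $4^{-k}[2^k]^*\psi$, with $\psi$ $\omega$-psh. Hence $\delta_G\geq\alpha_G=4^k\alpha$, which exceeds $t$ for $k$ large.
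\end{proof}

\section{The limiting Green's function}\label{sectg}
In place of the partial $C^0$ estimate we use the lower bound for $E$ from Proposition \ref{minimizer}, which holds for critical exponents too, together with Demailly's regularization. For an $\omega$-psh function $u$ with $\sup_Xu=0$, let
$$u^s(x)=\int_{T_xX}u(\mathrm{exph}_x(s\zeta))\chi(|\zeta|^2)\,d\zeta+C_0(s+s^2),$$
where $\mathrm{exph}$ is the holomorphic part of the exponential map, $\chi$ is a smoothing kernel, and $C_0$ is a large constant depending only on $(X,\omega)$. The following facts are proved in \cite{De2}, \cite[\S1]{BD} and \cite[Lemma 4.1]{KN}. For small $s$, the function $u^s\geq u$ is convex and increasing in $\log s$. Given $\ve>0$, the function
\begin{equation}\label{KL}
\inf_{0<s\leq s_0}\big(u^s-c\log(s/s_0)\big)
\end{equation}
is $(1+\ve)\omega$-psh if $c,s_0>0$ are small enough, independently of $u$. Moreover, Fubini's theorem and the uniform $L^1$ bound for $u$ give $\int_X(u^s-u)\omega^n\leq Cs$.

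\begin{proof}[Proof of Theorem \ref{green}]
Write $M_j=\sup_X\vp_j$, $\rho_j=\vp_j-M_j$ and $\mu_j=\MA(\vp_j)$. Fix $L>1$ and $\ve\in(0,1)$. By Proposition \ref{minimizer},
$$\int_X(-\rho_j)\mu_j\leq-(n+1)E(\rho_j)\leq(n+1)M_j+C,$$
so $\mu_j(\rho_j<-LM_j)\leq(n+1)/L+o(1)$. The equation gives $\mu_j(\rho_j\geq-M_j/2)\to0$, and also $\mu_j\leq Ce^{bLM_j}\omega^n$ on $\{\rho_j\geq-LM_j\}$. If $s_j=e^{-2bLM_j}$, then the set $\{\rho_j^{s_j}>\rho_j+1\}$ has volume at most $Cs_j$. Therefore
\begin{equation}\label{good}
Z_j=\{-LM_j\leq\rho_j<-M_j/2,\ \rho_j^{s_j}\leq\rho_j+1\}\quad\text{satisfies}\quad\liminf_{j}\mu_j(Z_j)\geq1-\frac{n+1}{L}.
\end{equation}

Let $\psi_j$ be the function \eqref{KL} for $u=\rho_j$, where we also require $c\leq\ve/(20bL)$ and $s_0<1$. Then $w_j=(1+\ve)\psi_j$ is bounded and $\omega'$-psh, where $\omega'=(1+\ve)^2\omega$. On $Z_j$ we have $\psi_j\leq\rho_j+1+2cbLM_j$, and so for $j$ large
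\begin{equation}\label{below}
w_j\leq\rho_j-\frac{\ve M_j}{2}+2+4cbLM_j<\rho_j-\frac{\ve M_j}{4}\qquad\text{on }Z_j.
\end{equation}

Let $O$ be the open set of points $x$ such that $\rho^{s_1}(x)-c\log(s_1/s_0)>\rho^{s_0}(x)$ for some $s_1<s_0$. It contains $\{\rho>-\infty\}$. Since $\rho_j\to\rho$ in $L^1$, we have $\rho_j^s\to\rho^s$ uniformly on $X$ and uniformly for $s\in[s_1,s_0]$. By convexity, near $x\in O$ and for $j$ large the infimum defining $\psi_j$ may be taken over $[s_1,s_0]$. Hence $w_j$ converges, locally uniformly on $O$, to an $\omega'$-psh function $w\geq(1+\ve)\rho$.

Fix an open set $O'\Subset O$. For $j$ large, the set $Z_j'=\{w_j+\ve M_j/4<\rho_j\}$ is disjoint from $O'$, and it contains $Z_j$ by \eqref{below}. The comparison principle gives
$$V\mu_j(Z_j)\leq\int_{Z_j'}(\omega'+\ddbar\rho_j)^n\leq\int_{Z_j'}(\omega'+\ddbar w_j)^n\leq(1+\ve)^{2n}V-\int_{O'}(\omega'+\ddbar w_j)^n.$$
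We let $j\to\infty$, using \eqref{good} and the Bedford-Taylor convergence theorem, and then let $O'$ exhaust $O$. As $X\setminus O$ is pluripolar, we obtain a bound for the non-pluripolar mass of $w$:
$$\int_X\langle(\omega'+\ddbar w)^n\rangle\leq V\Big((1+\ve)^{2n}-1+\frac{n+1}{L}\Big).$$
By \cite{WN}, a less singular function has larger non-pluripolar mass. Since $w\geq(1+\ve)\rho$ and $\omega'+(1+\ve)\ddbar\rho\geq\omega_\rho$, the left hand side is at least $\int_X\langle\omega_\rho^n\rangle$. Letting $\ve\to0$ and $L\to\infty$ finishes the proof.
\end{proof}

\begin{remark}
Theorem \ref{main} leaves open whether the full set of solutions is compact for $t\notin\Gamma$. A divergent sequence would need $E(\vp_j)$ to be comparable to $\sup_X\vp_j$. Equivalently, the critical values of $m_t|_H$ would have to be unbounded below. This cannot happen for $n=1$.
\end{remark}

\begin{remark}
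We do not know whether $\Gamma$ is discrete, or whether all of its points occur as blowup exponents. Our argument only rules out accumulation from above. It would be interesting to compute the numbers $\delta(\xi)$ in terms of valuations, and to decide whether $Y_t$ is non-contractible for all large $t$ on every projective manifold.
\end{remark}

\begin{remark}
Projectivity is what provides the finite-dimensional space $W$. It is natural to ask whether Theorems \ref{main} and \ref{green} hold on all compact K\"ahler manifolds, and under which conditions the limit $\rho$ has analytic singularities, as it does along Aubin's path \cite{MT}.
\end{remark}

\end{document}
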